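# C\*-superrigidity, unique Cartan subalgebras, and quotients of Roe algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the rigidity of uniform Roe algebras is a case of a general superrigidity phenomenon. Let $\mathcal G$ be a σ-compact principal étale groupoid whose unit space is a closed subset of an extremally disconnected compact space. Then $C^*_r(\mathcal G)$ determines $\mathcal G$ up to equivalence among all principal étale groupoids. We obtain infinite-dimensional unital simple C\*-algebras with a unique Cartan subalgebra up to unitary conjugacy. We also prove, in ZFC, that every nonzero quotient of the Roe algebra or uniform Roe algebra of a countable group determines the group up to coarse equivalence.

## 1. Introduction

Throughout, $S,T$ are infinite uniformly locally finite metric spaces, and $\Gamma,\Lambda$ are countably infinite groups with proper right-invariant metrics. We write $C^*_u(S)$ for the uniform Roe algebra, $C^*(S)$ for the Roe algebra, and $\mathcal K$ for the compact operators. Groupoids are locally compact, Hausdorff and étale.

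### Previous results

Špakula and Willett [SW] proved that, under property A, these algebras determine $S$ up to coarse equivalence. Property A was removed for $C^*_u(S)$ in [B+], and for $C^*(S)$ by Martínez and Vigolo [MV]. Vignati [Vi] proved that $C^*_u(S)$ determines $S$ up to bijective coarse equivalence, and Zhang [Zh] extended this to non-metrizable coarse spaces.

Extending work of White and Willett [WW], Vignati also proved that every *Roe Cartan* subalgebra of $C^*_u(S)$ is unitarily conjugate to $\ell^\infty(S)$. Such a subalgebra is assumed to be isomorphic to $\ell^\infty$ and to satisfy a countability condition. So in all these theorems both competing structures come from coarse spaces, and the compact operators play a central role in the proofs.

For the coronas $C^*_u(S)/\mathcal K$, rigidity was known under the forcing axioms $\mathrm{OCA_T}+\mathrm{MA}_{\aleph_1}$ ([BFV], [B+, Theorem 1.5]). It fails for general spaces under the continuum hypothesis [BrF].

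Ozawa and Popa [OP] found II$_1$ factors with a unique Cartan subalgebra up to unitary conjugacy. For C\*-algebras, non-uniqueness is typical [LR]. To our knowledge, no infinite-dimensional unital simple C\*-algebra with this uniqueness property was known.

### New results

In this paper an **F-space** is a compact, totally disconnected Hausdorff space in which any two disjoint countable unions of clopen sets are separated by a clopen set. Extremally disconnected compact spaces are F-spaces, and so are closed subsets of F-spaces. Examples are $\beta S$, $\partial S=\beta S\setminus S$, universal minimal flows, Furstenberg boundaries, and the spectrum of $L^\infty$.

**Theorem A (superrigidity).** *Let $\mathcal G$ be a σ-compact principal groupoid whose unit space is an F-space. Let $(\mathcal H,\Sigma)$ be any twisted principal groupoid. If $C^*_r(\mathcal G)$ and $C^*_r(\mathcal H,\Sigma)$ are stably isomorphic, then $\mathcal G$ and $\mathcal H$ are equivalent groupoids. If $\mathcal G$ is minimal, it suffices that $\mathcal H$ be effective rather than principal.*

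This covers every free action of a countable group on an F-space. No amenability is assumed, and nothing is assumed about the unit space of $\mathcal H$.

A *weak diagonal* is a C\*-diagonal without the requirement that the conditional expectation be faithful (see §2).

**Theorem B (unique diagonal).** *Let $I$ be a proper closed ideal of $C^*_u(S)$. Assume either that $I$ is generated by $I\cap\ell^\infty(S)$, as for $I=0$ and $I=\mathcal K$, or that $S$ is a group. Then every weak diagonal of $C^*_u(S)/I$ is unitarily conjugate to the image of $\ell^\infty(S)$.*

Already for $I=0$ this strengthens Vignati's uniqueness theorem. It cannot be extended to all Cartan subalgebras [WW, §3]. For simple quotients of uniform Roe algebras of groups, however, it can. Let $X_\Gamma$ be the universal minimal flow of $\Gamma$, and put $\mathcal S_\Gamma=C(X_\Gamma)\rtimes_r\Gamma$.

**Theorem C (unique Cartan subalgebra).** *The unital simple C\*-algebra $\mathcal S_\Gamma$ has exactly one Cartan subalgebra up to unitary conjugacy. Moreover, $\mathcal S_\Gamma$ and $\mathcal S_\Lambda$ are stably isomorphic if and only if $\Gamma$ and $\Lambda$ are coarsely equivalent. They are isomorphic if and only if $\Gamma$ and $\Lambda$ are bijectively coarsely equivalent.*

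These algebras can be nuclear, for instance when $\Gamma=\mathbb Z$. They are nonseparable, and Proposition 6.1 shows that this is unavoidable.

**Theorem D (quotients and coronas).** *Let $\mathcal R$ stand for either $C^*_u$ or $C^*$.*

1. *If some nonzero quotient of $\mathcal R(\Gamma)$ is isomorphic to a quotient of $\mathcal R(\Lambda)$, then $\Gamma$ and $\Lambda$ are coarsely equivalent. In particular, corona rigidity for groups holds in ZFC.*
2. *Assume that every automorphism of $\mathcal P(\mathbb N)/\mathrm{Fin}$ is induced by a bijection between cofinite sets. If $\mathcal R(S)/\mathcal K\cong\mathcal R(T)/\mathcal K$, then $S$ and $T$ are coarsely equivalent. For $\mathcal R=C^*_u$, the coronas are isomorphic if and only if $S$ and $T$ have bijectively coarsely equivalent cofinite subsets.*

The assumption in (2) follows from $\mathrm{OCA_T}$ alone [DFV].

**Theorem E.** *Let $\tau,\tau'$ be ergodic invertible measure-preserving transformations of $[0,1]$. The C\*-crossed products $L^\infty\rtimes_\tau\mathbb Z$ and $L^\infty\rtimes_{\tau'}\mathbb Z$ are isomorphic if and only if $\tau'$ is conjugate to $\tau$ or to $\tau^{-1}$.*

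This is the self-adjoint counterpart of Arveson's theorem [Ar] on non-self-adjoint algebras.

### Method

The core is a local conjugacy theorem (Theorem 4.1), in the spirit of Popa's intertwining of Cartan subalgebras. It rests on a uniform approximation principle (Proposition 3.1). That principle extends one of Braga and Farah [BF] but needs no weak topology. It is a metric version of Koppelberg's theorem [Ko] on chains of Boolean algebras.

We also use near inclusions in the sense of Christensen [Ch], random signs as in [MV], and Hall's marriage theorem as in [Wh, WW].

## 2. Weak diagonals

We write $A_1$ for the unit ball of $A$, and $\tilde M$ for the unitization of $M$. The notation $Q\subset_cQ'$ means that $\operatorname{dist}(z,Q')\le c$ for all $z\in Q$. We identify projections of $C_0(X)$ with compact open sets. Two pure states are *equivalent* if their GNS representations are. By Kadison's transitivity theorem, they are then conjugate by a unitary of $\tilde M$.

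Let $A=C_0(X)\subset M$ be an abelian C\*-subalgebra containing an approximate unit of $M$. A *normalizer* is an element $n\in M$ with $nAn^*\cup n^*An\subset A$. It determines a homeomorphism $\alpha_n:\{n^*n>0\}\to\{nn^*>0\}$ with
$$(n^*an)(x)=a(\alpha_nx)\,(n^*n)(x);$$
see [Ku]. Since $an=\lim_{\eta\downarrow0}n\,(n^*an)(n^*n+\eta)^{-1}$, we have
$$A_1n\subset\overline{nA_1}.\tag{2.1}$$

Call $A$ *regular* if its normalizers span a dense subspace of $M$. A regular subalgebra $A$ is:

- a **weak diagonal** if each $x\in X$ extends uniquely to a state $\omega_x$ of $M$, which is then pure;
- a **Cartan subalgebra** if it is maximal abelian and is the range of a faithful conditional expectation;
- a **C\*-diagonal** if it is both.

The image of a weak diagonal in a quotient of $M$ is a weak diagonal.

We use the Kumjian–Renault theorem [Ku, Re], valid without separability by [Ra]. It says that the Cartan inclusions are exactly the inclusions $C_0(\mathcal H^{(0)})\subset C^*_r(\mathcal H,\Sigma)$ with $\mathcal H$ effective. The normalizers are the elements supported on bisections, and $\mathcal H$ is the groupoid of germs of the maps $\alpha_n$. The C\*-diagonals correspond to principal $\mathcal H$.

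Call a regular $A$ **co-separable** if $M$ is generated by $A$ and a countable set. Then there is a countable set $\{n_1,n_2,\dots\}$, closed under products and adjoints, such that $\sum_in_iA$ is dense in $M$. It consists of normalizers and the unit of $\tilde M$, to which we associate the identity map of $X$.

**Lemma 2.1.** *Let $A$ be a weak diagonal and $x\in X$.*

*(a) For $m\in\tilde M$ and $\varepsilon>0$, there is a neighbourhood $U$ of $x$ such that $\|ama-\omega_x(m)a^2\|\le\varepsilon$ for all $a\in A$ with $0\le a\le1$ supported in $U$. In particular, $x\mapsto\omega_x(m)$ is continuous.*

*(b) In any representation $\pi$ of $M$, the projection $P$ onto the $x$-eigenspace of $A$ satisfies $P\pi(m)P=\omega_x(m)P$.*

*(c) An irreducible representation with an $x$-eigenvector $\xi$ is equivalent to the GNS representation of $\omega_x$. Its Hilbert space is a direct sum of one-dimensional eigenspaces of $A$, and each $\pi(n)\xi$, with $n$ a normalizer, lies in one of them. The states $\omega_x,\omega_{x'}$ are equivalent if and only if $x'=\alpha_n(x)$ for some $n$. In the co-separable case one can take $n=n_i$.*

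*(d) Suppose $X$ is totally disconnected, $p\in A$ is a projection and $m\in pMp$. Then the function $E(m):x\mapsto\omega_x(m)$ lies in the closed convex hull of the elements $umu$, where $u$ ranges over the self-adjoint unitaries of $Ap$.*

*(e) If $\alpha_n(x)=x$, then $\alpha_n$ is the identity near $x$.*

*Proof.* (a) We may assume $m=m^*$ and $\omega_x(m)=0$. If the claim fails, there are states $\varphi_U$ of the form $\psi(a\cdot a)/\psi(a^2)$, with $a$ supported in $U$, such that $|\varphi_U(m)|>\varepsilon$. As $U$ shrinks, any cluster point extends $x$ and so equals $\omega_x$. This is a contradiction.

(b) Every unit $x$-eigenvector induces the state $\omega_x$.

(c) By (b) and irreducibility, nonzero eigenspaces are one-dimensional. The vector $\pi(n)\xi$ is zero or an $\alpha_n(x)$-eigenvector, and these vectors span a dense subspace. In the co-separable case the vectors $\pi(n_i)\xi$ already do so.

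(d) By (a) and compactness, there are a finite partition $p=\sum p_i$ and scalars $\lambda_i$ with $\|p_imp_i-\lambda_ip_i\|\le\varepsilon$. Then $\sum p_imp_i$ is within $2\varepsilon$ of $E(m)$. It is the average of $umu$ over $u=\sum\pm p_i$.

(e) By (c), $\omega_x(n)\ne0$. Hence $\omega_{x'}(n)\neq0$ for $x'$ near $x$, and this forces $\alpha_n(x')=x'$. ∎

## 3. Uniform approximation and atoms

A **filtration** of $M$ is an increasing sequence of subsets $L_k$ with dense union, such that for each $k$ some $L_l$ contains $L_k+L_k$, $L_kL_k$ and $\mathbb DL_k$. Here $\mathbb D$ is the closed unit disc. For bounded $Q\subset M$ put
$$\rho(Q)=\inf_k\sup_{z\in Q}\operatorname{dist}(z,L_k),$$
and call $Q$ *small* if $\rho(Q)=0$.

Finite sets and bounded subsets of any $L_k$ are small. If $Q,Q'$ are small, so are $Q+Q'$, $QQ'$ and $\mathbb DQ$. If $Q\subset_cQ'$ with $Q'$ small, then $\rho(Q)\le c$.

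**Proposition 3.1.** *Let $C(X)$ be a C\*-subalgebra of $M$, where $X$ is an F-space. Then $C(X)_1$ is small for every filtration of $M$.*

*Proof.* Every contraction is within $\varepsilon$ of a sum of $N(\varepsilon)$ projections with coefficients in $\mathbb D$. So it suffices to show that the set of projections is small.

For a clopen set $p$, let $\beta(p)=\rho(\{e\text{ clopen}:e\le p\})$. If $p,q$ are disjoint, then
$$\beta(p+q)\le\max(\beta(p),\beta(q)).$$
Indeed, if $e\le p+q$ and $s,s'\in L_k$ are within $c$ of $ep,eq$ respectively, then $psp+qs'q$ is within $c$ of $e$. These elements form a small set.

Suppose $\beta(X)>c>0$. By compactness there is a point $x$ such that $\beta(p)>c$ for every clopen $p\ni x$. The projections below such a $p$ form the set $Q\cup(p-Q)$, where $Q=\{e\le p:x\notin e\}$. Hence $\rho(Q)>c$. We can therefore choose recursively disjoint clopen sets $e_k\not\ni x$ with
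$$\operatorname{dist}(e_k,L_k)>c.\tag{3.1}$$

Partition $\mathbb N$ into infinite sets $N_1,N_2,\dots$. For each $j$, separate $\bigcup_{k\in N_j}e_k$ from $\bigcup_{k\notin N_j}e_k$ by a clopen set, and then make these sets disjoint. This gives disjoint clopen sets $q_j$ with $e_k\le q_j$ for all $k\in N_j$.

The set $Q_j=\{sq_j:s\in L_j,\ \|s\|\le1+c\}$ is small. Choose $k_j\in N_j$ with $Q_j\subset_{c/2}L_{k_j}$. By separation again, there is a clopen set $e$ with $eq_j=e_{k_j}$ for all $j$.

Finally choose $j$ and $s\in L_j$ with $\|e-s\|\le c/2$. Then $\|e_{k_j}-sq_j\|\le c/2$, so $\operatorname{dist}(e_{k_j},L_{k_j})\le c$. This contradicts (3.1). ∎

**Corollary 3.2.** *Let $a_k\ne b_k$ $(k\in\mathbb N)$ be points of an F-space $X$. Then some clopen set contains exactly one of $a_k,b_k$ for infinitely many $k$.*

*Proof.* Otherwise the algebras $L_k=\{f:f(a_i)=f(b_i)\text{ for all }i\ge k\}$ form a filtration of $C(X)$. But a projection separating $a_k$ from $b_k$ has distance at least $1/2$ from $L_k$, contradicting Proposition 3.1. ∎

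Call a locally compact space **locally F** if every point has a compact open neighbourhood that is an F-space. All its compact open subsets are then F-spaces.

For the rest of this section, $A=C_0(X)\subset M$ is a weak diagonal with $X$ locally F, and $B=C_0(Y)\subset M$ is a weak diagonal or a Cartan subalgebra. For $y\in Y$, let $\psi_y$ be the unique state extending $y$, or, in the Cartan case, the composition of $y$ with the expectation. Let $(\pi_y,H_y,\xi_y)$ be its GNS triple. Let $\mu_y$ be the Radon probability measure on $X$ given by $\psi_y|_A$.

In both cases $y\mapsto\psi_y$ is weak\*-continuous. Moreover, $H_y$ has an orthonormal basis such that $\pi_y(n)\xi_y$ is a multiple of a basis vector for every normalizer $n$ of $B$.

**Lemma 3.3.** *For every compact open $U\subset X$ and $\varepsilon>0$, there is $\delta>0$ such that*
$$\mu_y\big(\{x\in U:\mu_y\{x\}<\delta\}\big)\le\varepsilon\qquad\text{for all }y\in Y.$$
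*In particular, every $\mu_y$ has an atom.*

*Proof.* The sets $L_k$ of sums of $k$ normalizers of $B$ form a filtration. By Proposition 3.1, choose $k$ with $C(U)_1\subset_{\sqrt{\varepsilon/2}}L_k$. Put $\delta=\varepsilon^2/(12k)$.

Fix $y$, and take coordinates $\zeta(h)$ in the basis above. For $a\in C(U)_1$, the vector $\zeta=\pi_y(a)\xi_y$ has distance at most $\sqrt{\varepsilon/2}$ from the vectors with at most $k$ nonzero coordinates. By Cauchy–Schwarz,
$$\|\zeta\|_2^2\le\varepsilon/2+\sqrt k\,\|\zeta\|_4^2.\tag{3.2}$$
By approximation in $L^2(\mu_y)$, this also holds for Borel functions $a$ with $|a|\le1_U$.

Let $W=\{x\in U:\mu_y\{x\}<\delta\}$. By regularity and compactness of $U$, we can partition $W$ into finitely many Borel sets $W_i$ of measure less than $\delta$. The vectors $\zeta_i=\pi_y(1_{W_i})\xi_y$ are orthogonal and satisfy $\|\zeta_i\|^2<\delta$. Bessel's inequality gives $\sum_i|\zeta_i(h)|^2\le\delta$ for each coordinate $h$. For independent random signs,
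$$\mathbb E\Big\|\sum_i\pm\zeta_i\Big\|_4^4\le3\sum_h\Big(\sum_i|\zeta_i(h)|^2\Big)^2\le3\delta .$$
Apply (3.2) to a choice of signs satisfying this bound. It gives $\mu_y(W)\le\varepsilon/2+\sqrt{3k\delta}=\varepsilon$. ∎

## 4. The local conjugacy theorem

A **link** from $A$ to $B$ is a partial isometry $v\in M$ with $v^*v\in A$, $vv^*\in B$ and $vAv^*=Bvv^*$.

**Theorem 4.1.** *Let $A=C_0(X)$ and $B=C_0(Y)$ be weak diagonals of $M$, with $X$ locally F. Suppose that at least one of $A,B$ is co-separable. Then, as $v$ ranges over the links, the sets $v^*v$ cover $X$ and the sets $vv^*$ cover $Y$.*

### Proof when $B$ is co-separable

We first show that if $\omega_x$ and $\psi_y$ are equivalent, then some link $v$ has $x\in v^*v$ and $y\in vv^*$. After conjugating $B$ by a unitary, we may assume $\omega_x=\psi_y$. Fix a compact open set $p_0\ni x$.

Let $(n_i)$ witness the co-separability of $B$. Let $L_k$ be the set of sums of at most $k$ elements of $\bigcup_{i\le k}\overline{n_iB_1}$. By (2.1), this is a filtration, so $(Ap_0)_1$ is small. Applying Lemma 2.1(a) to $B$ and finitely many of the $n_i$ gives the following.

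> $(*)$ For $y'\in Y$ and $\eta>0$, there is a neighbourhood $V$ of $y'$ such that $b\,(Ap_0)_1\,b\subset_\eta B$ for all $b\in B$ with $0\le b\le1$ supported in $V$.

**Step 1: corners of $A$ and $B$ are close.** Put $\varepsilon=1/100$. Apply $(*)$ at $y$ with $\eta=\varepsilon/3$, and choose such a $b$ with $b(y)=1$. Since $\omega_x((1-b)^2)=0$, Lemma 2.1(a) gives a compact open $p$ with $x\in p\le p_0$ and $\|(1-b)p\|\le\varepsilon/3$. Hence
$$(Ap)_1\subset_\varepsilon B.$$

By functional calculus, each projection $e\in Ap$ is within $2\varepsilon$ of a projection $\theta(e)\in B$. Distinct commuting projections are at distance one. So $\theta(e)$ is unique, and $\theta$ preserves products and orthogonal sums. It extends to an injective \*-homomorphism $\theta:Ap\to Bq$, where $q=\theta(p)$. Positive contractions of $Ap$ lie in the closed convex hull of the projections, so
$$\|\theta(a)-a\|\le8\varepsilon\|a\|\qquad(a\in Ap).$$

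Let $c\in(Bq)_1$. Then $\|[a,c]\|\le16\varepsilon$ for all $a\in(Ap)_1$. Lemma 2.1(d) gives $\|pcp-E(pcp)\|\le16\varepsilon$. Also $\|c-pcp\|\le4\varepsilon$. Thus $\|c-\theta(E(pcp))\|\le28\varepsilon<1$. By Riesz's lemma, $\theta$ maps onto $Bq$.

**Step 2: off-diagonal terms vanish at small scales.** We claim that for each $\eta>0$, every $x'\in p$ has a clopen neighbourhood $p'\le p$ such that
$$\|\theta(e')e\|^2\le6\eta\qquad\text{for all disjoint clopen }e,e'\le p'.\tag{4.1}$$

Apply $(*)$ at the point of $Y$ corresponding to $x'$ under $\theta$. We get a clopen set $p_1$ with $x'\in p_1\le p$ such that $q_1=\theta(p_1)$ satisfies $q_1(Ap)_1q_1\subset_\eta B$. Put $\lambda=\omega_{x'}(q_1)\ge1-2\varepsilon$. By Lemma 2.1(a), choose $p'$ with $x'\in p'\le p_1$ and $\|p'q_1p'-\lambda p'\|\le\eta$.

Given $e,e'$ as in (4.1), put
$$h=q_1eq_1,\qquad f=\theta(e')\le q_1,\qquad g=fhf=fef.$$
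Then $\|h^2-\lambda h\|\le\eta$. Since $\operatorname{dist}(h,B)\le\eta$, we have $\|[h,f]\|\le2\eta$. Therefore $\|g^2-\lambda g\|\le3\eta$.

On the other hand, $g\ge0$ and $\|g\|=\|\theta(e')e\|^2\le4\varepsilon^2$. Hence
$$\tfrac12\|g\|\le\|g\|(\lambda-\|g\|)\le3\eta,$$
which is (4.1).

**Step 3: $\theta$ is implemented inside $M$.** For a finite clopen partition $\mathcal P$ of $p$, put
$$t_{\mathcal P}=\sum_{r\in\mathcal P}\theta(r)r\in qMp.$$
Suppose each member of $\mathcal P$ lies in a neighbourhood satisfying (4.1), and let $\mathcal Q$ refine $\mathcal P$. If $r\in\mathcal P$ splits as $\sum_jr_j$ in $\mathcal Q$, then
$$\theta(r)r-\sum_j\theta(r_j)r_j=\sum_{j\ne l}\theta(r_j)r_l=4\,\mathbb E\big[\theta(r-e)e\big],$$
where $e$ contains each $r_j$ independently with probability $1/2$. This element has norm at most $4\sqrt{6\eta}$. For different $r$, these elements have orthogonal left supports and orthogonal right supports. So $\|t_{\mathcal P}-t_{\mathcal Q}\|\le4\sqrt{6\eta}$.

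The net $(t_{\mathcal P})$ therefore converges in norm to some $t\in qMp$, and $\theta(a)t=ta$ for all $a\in Ap$.

Each $t_{\mathcal P}$ is the average of $\theta(u)u$ over $u=\sum\pm r$. So $t$ is a contraction within $8\varepsilon$ of both $p$ and $q$. Hence $t^*t$ is invertible in $pMp$, and $tt^*$ is invertible in $qMq$. Also $t^*t$ commutes with $Ap$. Thus $v=t(t^*t)^{-1/2}$ satisfies
$$v^*v=p,\qquad vv^*=q,\qquad vav^*=\theta(a)\quad(a\in Ap).$$
So $v$ is a link. We have $y\in q$ because $\psi_y(q)=\omega_x(q)>0$.

**Step 4: all points are covered.** For each $y\in Y$, Lemma 3.3 gives an atom $x$ of $\mu_y$. Then $\pi_y$ has an $x$-eigenvector, so $\psi_y$ is equivalent to $\omega_x$. Hence the sets $vv^*$ cover $Y$, and the links generate $M$ as a closed ideal.

Now let $x\in X$, and let $\pi$ be the GNS representation of $\omega_x$. Some link has $\pi(v)\ne0$. Since $\pi$ has a basis of $A$-eigenvectors, $\pi(v)$ carries one of them to a nonzero $B$-eigenvector. So $\omega_x$ is equivalent to some $\psi_y$, and $x$ is covered too. ∎

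### Proof when $A$ is co-separable

It suffices to show that $Y$ is locally F, since the first case then applies with $A$ and $B$ interchanged.

**Lemma 4.2.** *Let $U\subset X$ be compact open. Let $R\subset U\times U$ be a closed set such that $\omega_x$ and $\omega_{x'}$ are equivalent for all $(x,x')\in R$. Then every $x_0\in U$ has a compact open neighbourhood $W\subset U$ such that $R\cap(W\times W)$ lies in the diagonal.*

*Proof.* The set $\{n^*n>0\}$ is a countable union of compact open sets for each normalizer $n$. So, by Lemma 2.1(c), $R$ is covered by the graphs of countably many homeomorphisms $g_j$ between clopen subsets of $U$, each a restriction of some $\alpha_n$.

We claim that finitely many graphs suffice. Otherwise choose $(x_k,x_k')\in R$ outside the first $k$ graphs. For fixed $j$, every subsequence has a further subsequence lying in a closed set disjoint from the graph of $g_j$. This is clear if $x_k\notin\operatorname{dom}g_j$ infinitely often. If not, then $g_jx_k\ne x_k'$ for large $k$, and Corollary 3.2 gives a clopen set $C$ with $1_C(g_jx_k)\ne1_C(x_k')$ infinitely often. A cluster point of a diagonal subsequence then lies in $R$ but in none of the graphs. This proves the claim.

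For each of the finitely many $g_j$, one of three things happens: $x_0$ is outside its domain, or $g_j$ moves $x_0$, or $g_j$ is the identity near $x_0$ by Lemma 2.1(e). In each case all sufficiently small $W$ work. ∎

Fix $y_0\in Y$. By Lemma 3.3, after conjugating $B$ by a unitary we may assume $\psi_{y_0}=\omega_{x_0}$ for some $x_0\in X$. Choose a compact open $U\ni x_0$ and a compact neighbourhood $V_0$ of $y_0$. Take $\delta$ from Lemma 3.3 for $U$ and $\varepsilon=1/8$.

The function $(x,y)\mapsto\mu_y\{x\}$ is upper semicontinuous, because $y\mapsto\mu_y(C)$ is continuous for each compact open $C$. Hence
$$R=\{(x,x')\in U\times U:\ \mu_y\{x\}\ge\delta\text{ and }\mu_y\{x'\}\ge\delta\text{ for some }y\in V_0\}$$
is closed. By Lemma 2.1(c), it satisfies the hypothesis of Lemma 4.2. Let $W\ni x_0$ be given by that lemma, and put
$$V=\{y\in V_0:\mu_y(W)\ge7/8\}.$$
This is a compact neighbourhood of $y_0$.

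For $y\in V$, the atoms of $\mu_y$ in $W$ of mass at least $\delta$ have total mass at least $3/4$. By the choice of $W$ there is only one such atom. Call it $f(y)$. The graph of $f:V\to W$ is the closed set where $\mu_y\{x\}\ge3/4$, so $f$ is continuous.

The map $f$ is also injective. Suppose $f(y)=f(y')=x$ with $y\ne y'$. Then $\xi_y$ and $\xi_{y'}$ are realized as orthogonal unit vectors in the GNS space of $\omega_x$. Each has a component of squared norm at least $3/4$ in the one-dimensional $x$-eigenspace. This contradicts Bessel's inequality.

So $V$ is homeomorphic to a closed subset of an F-space. It is therefore an F-space, and it contains a compact open neighbourhood of $y_0$. Thus $Y$ is locally F, and Theorem 4.1 is proved. ∎

## 5. Cartan subalgebras of simple algebras, and Theorem A

**Proposition 5.1.** *Let $M$ be simple, with a weak diagonal $A=C_0(X)$ such that $X$ is locally F. Then every Cartan subalgebra $B=C_0(Y)$ of $M$ is a C\*-diagonal.*

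*Proof.* Write $M=C^*_r(\mathcal H,\Sigma)$ with $\mathcal H$ effective and $\mathcal H^{(0)}=Y$. Since $M$ is simple, $\mathcal H$ is minimal. So it suffices to find a nonempty open set of points with trivial isotropy.

Choose a compact open $U\subset X$ such that the open set $V_0=\{y:\mu_y(U)>1/2\}$ is nonempty. By Lemma 3.3,
$$c=\inf_{y\in V_0}\max_{x\in U}\mu_y\{x\}>0.$$
Choose $y_0\in V_0$ at which the maximum is less than $1.01c$. There is a finite clopen partition $U=\bigsqcup p_i$ with $\mu_{y_0}(p_i)<1.01c$ for all $i$. These inequalities persist on an open neighbourhood $V\subset V_0$ of $y_0$.

Choose $s_i\in C_c(\mathcal H,\Sigma)$ with $\|s_i-p_i\|\le\sqrt c/10$. Let $K\subset\mathcal H$ be a compact set containing the supports of all the $s_i^*s_i$. The compact set $K\setminus Y$ is covered by finitely many compact subsets of open bisections disjoint from $Y$. By effectiveness, the set $N$ of points having an isotropy arrow in $K\setminus Y$ is closed and nowhere dense. We show that every $y\in V\setminus N$ has trivial isotropy.

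We work in $H_y$ and omit $\pi_y$. Choose $x\in U$ with $\mu_y\{x\}\ge c$, say $x\in p_i$. Let $P$ be the projection onto the $x$-eigenspace of $A$. Then $\|p_i\xi_y\|\ge\sqrt c$ and $\|(1-P)p_i\xi_y\|\le\sqrt c/10$. Put $s=s_i/\|s_i\xi_y\|$ and $\zeta=s\xi_y$. It follows that
$$\|(1-P)\zeta\|\le2/9.$$

Let $F\in\pi_y(B)''$ be the projection onto the $y$-eigenspace of $B$, which is spanned by the isotropy arrows at $y$. Since $y\notin N$, the element $s^*s$ vanishes on the nontrivial isotropy at $y$. Hence $Fs^*sF=F$.

Suppose $h$ is a nontrivial isotropy arrow at $y$. Choose a contraction $n$ supported on a bisection, with $|n(h)|=1$. Then $n\xi_y$ is a unit vector in the range of $F$, orthogonal to $\xi_y$. It also induces the state $\psi_y$, since the expectation $E_B$ satisfies $E_B(n^*mn)=n^*E_B(m)n$.

So $\zeta'=sn\xi_y$ is a unit vector orthogonal to $\zeta$ that induces the same state as $\zeta$. In particular $\|(1-P)\zeta'\|\le2/9$. Moreover $\zeta'=z\zeta$ for the contraction $z=sFnFs^*\in\pi_y(M)''$. By Lemma 2.1(b), $PzP=\lambda P$ for some $\lambda\in\mathbb D$. Therefore
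$$1\le\|\zeta'-\lambda\zeta\|\le\|(1-P)\zeta'\|+\|Pz(1-P)\zeta\|+\|\lambda(1-P)\zeta\|\le2/3,$$
a contradiction. ∎

**Proof of Theorem A.** Replace both groupoids by their products with the full equivalence relation on $\mathbb N$. This does not change their equivalence classes. We may then write $M=C^*_r(\mathcal G)=C^*_r(\mathcal H,\Sigma)$, with canonical subalgebras $A=C_0(X)$ and $B=C_0(Y)$.

The space $X$ is locally F. The C\*-diagonal $A$ is co-separable, because countably many compact open bisections cover $\mathcal G$. The algebra $B$ is a C\*-diagonal too: in the minimal case $M$ is simple and Proposition 5.1 applies. So Theorem 4.1 applies.

We claim that $A\oplus B$ is a C\*-diagonal in $M_2(M)$. Only regularity needs checking. If $v$ is a link and $n$ normalizes $A$, then $vn\otimes e_{21}$ normalizes $A\oplus B$. These elements span a dense subspace of $M\otimes e_{21}$, since the sets $vv^*$ cover $Y$.

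The groupoid of this C\*-diagonal has unit space $X\sqcup Y$. Its restrictions to the two clopen pieces are $\mathcal G$ and $\mathcal H$. By Theorem 4.1, each piece meets every orbit. Hence $\mathcal G$ and $\mathcal H$ are equivalent. ∎

## 6. Unitary conjugacy

Suppose that $M$ is unital in Theorem 4.1. By compactness and cutting down, there are links $v_1,\dots,v_k$ with $\sum v_iv_i^*=1$. To prove that $A$ and $B$ are unitarily conjugate, it suffices to find partial isometries $w_i$ normalizing $A$ with
$$w_i^*w_i=v_i^*v_i,\qquad\sum_iw_iw_i^*=1.\tag{6.1}$$
Indeed, $u=\sum v_iw_i^*$ is then a unitary with $uAu^*=B$.

A *partial translation* of $S$ is a bijection between subsets of $S$ that moves points a bounded distance. Each set $\{d\le r\}\subset S\times S$ is a finite union of graphs of partial translations. Hence the standard C\*-diagonal $\ell^\infty(S)\subset C^*_u(S)$ is co-separable. We write $F^{+r}$ for the $r$-neighbourhood of $F\subset S$.

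**Proof of Theorem B.** Let $\kappa$ be the quotient map and $A=\kappa(\ell^\infty(S))$. This is a co-separable weak diagonal whose spectrum is closed in $\beta S$. Given a weak diagonal $B$, take links $v_1,\dots,v_k$ as above, and write $v_i^*v_i=\kappa(1_{P_i})$. Let $P=\bigsqcup_iP_i$, with the natural map $j:P\to S$.

Approximate a lift of the row $(v_1,\dots,v_k)$. This gives $R>0$ and an operator $t:\ell^2(P)\to\ell^2(S)$ such that $t_{s,z}=0$ whenever $d(s,jz)>R$, and
$$\|\kappa(tt^*-1)\|<1,\qquad\|\kappa(t^*t-1_P)\|<1.$$

Call $N\subset S$ *null* if $1_N\in I$. Subsets, finite unions and $r$-neighbourhoods of null sets are null.

*Claim.* There are a null set $N$ and $R'>0$ with the following property. In the bipartite graph joining $z\in P$ to $s\in S$ when $d(s,jz)\le R'$, each finite subset $F$ of $S\setminus N$, or of $P\setminus j^{-1}N$, has at least $|F|$ neighbours.

Suppose first that $I$ is generated by $I\cap\ell^\infty(S)$. Then the projections $1_N$, with $N$ null, form an approximate unit of $I$. So for some null $N$, the operator $t^*$ is injective on $\ell^2(S\setminus N)$ and $t$ is injective on $\ell^2(P\setminus j^{-1}N)$. Counting dimensions proves the claim with $R'=R$.

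If $S$ is an amenable group, every ideal is of this kind. Indeed, by Lemma 2.1(d), all Fourier coefficients of an element of $I\subset\ell^\infty(S)\rtimes_rS$ lie in $I$. By amenability, each element lies in the closed span of the terms of its Fourier series.

Now let $S$ be a nonamenable group. Let $L\ge k$ bound the size of $R$-balls, and choose $r$ with $|F^{+r}|\ge L|F|$ for all finite $F\subset S$. The set $N_0=S\setminus(jP)^{+R}$ is null, since $1_{N_0}t=0$ and $\kappa(tt^*)$ is invertible. Put $N=N_0^{+r}$ and $R'=R+r$.

A finite set $F\subset P$ has at least $|(jF)^{+r}|\ge|F|$ neighbours. If $F\subset S\setminus N$ is finite, every point of $F^{+r}$ is within $R$ of a point of $jP$, and each point of $jP$ accounts for at most $L$ of them. So $F$ has at least $|F|$ neighbours. This proves the claim.

The graph is locally finite. Hall's theorem gives a matching covering $S\setminus N$ and a matching covering $P\setminus j^{-1}N$. The Schröder–Bernstein argument gives a single matching covering both. Its restrictions to the sets $P_i$ are partial translations. The images under $\kappa$ of the associated partial isometries satisfy (6.1). ∎

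**Proof of Theorem C.** Recall that $C^*_u(\Gamma)=C(\beta\Gamma)\rtimes_r\Gamma$. The action on $\beta\Gamma$ is free, and every minimal closed invariant subset is isomorphic to $X_\Gamma$ [El]. Thus $\mathcal S_\Gamma$ is a simple quotient of $C^*_u(\Gamma)$. Proposition 5.1 and Theorem B give the uniqueness of its Cartan subalgebra.

Next we show:
$$\text{every simple quotient of }C^*_u(\Gamma)\text{ is isomorphic to }\mathcal S_\Gamma.\tag{6.2}$$
Let $I$ be a maximal ideal. Then $I\cap C(\beta\Gamma)$ vanishes on some minimal closed invariant set $X_0$. Since $E(I)\subset I$ by Lemma 2.1(d), the ideal $I$ lies in the kernel of the restriction map onto $C(X_0)\rtimes_r\Gamma$. By maximality it equals that kernel.

Coarsely equivalent spaces have stably isomorphic uniform Roe algebras [BNW, Theorem 4], and bijectively coarsely equivalent spaces have isomorphic ones. So (6.2) gives both "if" statements.

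Suppose $\mathcal S_\Gamma$ and $\mathcal S_\Lambda$ are stably isomorphic. By Theorem A, the two transformation groupoids are equivalent. An equivalence is a locally compact space with commuting proper cocompact actions of $\Gamma$ and $\Lambda$. By Gromov's criterion [Sh, §2.1], the existence of such a space implies that the groups are coarsely equivalent.

If $\mathcal S_\Gamma\cong\mathcal S_\Lambda$, uniqueness of the Cartan subalgebra gives an isomorphism of the transformation groupoids. Let $c:\Gamma\times X_\Gamma\to\Lambda$ be its cocycle. For fixed $x$, the map $c(\cdot,x)$ is a bijection. For fixed $g$, the elements $c(gh,x)c(h,x)^{-1}=c(g,hx)$ lie in a finite set, by compactness. The same holds for the inverse, so $c(\cdot,x)$ is a bijective coarse equivalence. ∎

**Proposition 6.1.** *Let $M$ be separable, unital, simple and infinite-dimensional, with a Cartan subalgebra $A=C(X)$. Then some Cartan subalgebra of $M$ is not unitarily conjugate to $A$.*

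*Proof.* The space $X$ has no isolated points, since $M$ has no one-dimensional corner. Let $\nu$ be a nonatomic probability measure on $X$, and let $E$ be the expectation. In the GNS representation of $\nu\circ E$, the vectors coming from normalizers have nonatomic spectral measures. So $A$ has no eigenvectors there.

This representation is faithful, so convex combinations of its vector states are dense in the state space. Hence, for each $k$, the closed set of states whose restriction to $A$ has an atom of mass at least $1/k$ is nowhere dense. The pure states form a $G_\delta$, which is dense by Glimm's lemma. So some pure state $\varphi$ is nonatomic on $A$. The closed span of the $A$-eigenvectors in $\pi_\varphi$ is a proper invariant subspace, so it is zero.

The automorphism group of a separable simple C\*-algebra acts transitively on its pure states [KOS]. So for some automorphism $\alpha$, the state $\varphi$ restricts to a character of $\alpha(A)$. Then $\alpha(A)$ has an eigenvector in $\pi_\varphi$, whereas no unitary conjugate of $A$ has one. ∎

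**Proof of Theorem E.** The "if" direction is clear. For the converse, write $A=L^\infty=C(X)$, so that $X$ is an F-space. For each $n\ne0$, the interval has a finite measurable partition into sets $C$ with $\tau^nC\cap C$ null. So $\mathbb Z$ acts freely on $X$, and $A$ is a co-separable C\*-diagonal in $A\rtimes_\tau\mathbb Z$.

Let $B$ be any C\*-diagonal. Take links $v_i$ as above, and put $p_i=v_i^*v_i$ and $h=\sum p_i\in C(X,\mathbb Z)$. Then $h$ and $1$ have the same class in $K_0(A\rtimes_\tau\mathbb Z)$. By the Pimsner–Voiculescu sequence, $h-1=g\circ\tau-g$ for some $g\in C(X,\mathbb Z)$.

Put $l_i=\sum_{i'<i}p_{i'}$, and map $x\in p_i$ to $\tau^{g(x)+l_i(x)}x$. Along an orbit, the $h(\tau^nx)$ copies of $\tau^nx$ go to the positions in $[a_n,a_{n+1})$, where $a_n=n+g(\tau^nx)$. These intervals tile $\mathbb Z$. So the map $\bigsqcup p_i\to X$ is a bijection given locally by powers of $\tau$. It yields (6.1), and $B$ is unitarily conjugate to $A$.

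An isomorphism of the two crossed products can therefore be chosen to preserve $L^\infty$. It induces an isomorphism of groupoids, and hence a nonsingular orbit equivalence with bounded cocycles. This orbit equivalence preserves the measure, by ergodicity. Belinskaya's theorem [Be] states that two ergodic probability-preserving transformations with the same orbits and an integrable orbit cocycle are conjugate up to inversion. This finishes the proof. ∎

## 7. Proof of Theorem D

Let $\Delta_r$ be the closure of $\{d\le r\}$ in $\beta S\times\beta S$, and use the same notation for $T$. It is a finite union of graphs of homeomorphisms between clopen sets, induced by partial translations. Write $x\sim x'$ if $(x,x')\in\Delta_r$ for some $r$. Every ultrafilter contains an $r$-separated set, since $S$ is a finite union of such sets.

**Lemma 7.1.** *Let $F\subset S\times T$ be a finite union of graphs of partial bijections, with cofinite projections to $S$ and $T$. Suppose that $x\sim x'\Leftrightarrow y\sim y'$ for all $(x,y),(x',y')\in\overline F\cap(\partial S\times\partial T)$. Then $F$ defines a coarse equivalence.*

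*Proof.* If not, then by symmetry we may assume there are $(s_n,t_n),(s_n',t_n')\in F$ with $d(s_n,s_n')$ bounded and $d(t_n,t_n')\to\infty$. Since $F$ has finite fibres, all four sequences leave every finite set. Pass to a subsequence with $d(t_n,t_m')\ge\min(n,m)$ for all $n,m$. The limits along a free ultrafilter satisfy $x\sim x'$ and $y\not\sim y'$, a contradiction. ∎

### Uniform Roe algebras

For (1), pass to a common simple quotient, and use (6.2) and Theorem C.

For (2), Theorem B lets us assume that the isomorphism maps $C(\partial S)$ onto $C(\partial T)$. The resulting homeomorphism preserves $\sim$ in both directions, by Lemma 2.1(c). By hypothesis it is induced by a bijection between cofinite sets, and this bijection is a coarse equivalence by Lemma 7.1. The converse is immediate. ∎

### Roe algebras

Recall that $C^*(S)$ is the closure of the locally compact operators of finite propagation on $\ell^2(S;H)$, where $H=\ell^2(\mathbb N)$. Let
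$$M=C^*(S)/I=C^*(T)/J\ne0.$$
Every nonzero ideal of a Roe algebra contains the compacts. Passing to a further nonzero quotient if necessary, we may assume that both $I$ and $J$ contain the compacts.

Operators of finite propagation over $S$ or over $T$ define multipliers of $M$, and we use the same letters for their images. Let $M_R$ be the image of the locally compact operators of propagation at most $R$ over $S$. These sets form a filtration of $M$. Put $D_S=\ell^\infty(S,\mathcal K(H))$, and define $D_T$ likewise. For $x\in\beta S$ and $y\in\beta T$, define projections in $M^{**}$ by
$$e_x=\inf_{U\in x}1_U,\qquad f_y=\inf_{V\in y}1_V .$$

For $m\in M$ we have
$$\|e_xmf_y\|=\inf_{U\in x,\,V\in y}\|1_Um1_V\|.\tag{7.1}$$
To see the nontrivial inequality, let $c$ be the infimum. Choose functionals $\varphi_{U,V}=\varphi_{U,V}(1_U\cdot1_V)$ of norm at most one with $\varphi_{U,V}(m)\ge c$. A weak\* cluster point $\varphi$ satisfies $\varphi=\varphi(1_U\cdot1_V)$ for all $U\in x$ and $V\in y$. So $\varphi(e_xmf_y)=\varphi(m)\ge c$. In particular, (7.1) shows that $\|e_xmf_y\|$ is upper semicontinuous in $(x,y)$.

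Each of the following steps also holds with $S$ and $T$ interchanged. Steps 3 and 4 adapt the arguments of [MV] to the bidual.

**Step 1: local units.** *For $t_1,t_2,\ldots\in C^*(T)$, there is a projection $q\in D_T$ such that every $t_n-qt_nq$ is compact.*

Enumerate $T=\{z_1,z_2,\dots\}$. Choose finite-rank projections $q_k\le1_{z_k}$ such that $(1_{z_k}-q_k)t_n$ and $(1_{z_k}-q_k)t_n^*$ have norm at most $2^{-k}$ for $n\le k$. Take $q=\sum q_k$.

**Step 2: uniform approximation.** *For $r\ge0$ and $\varepsilon>0$, there is $R$ such that every locally compact contraction of propagation at most $r$ over $T$ has distance at most $\varepsilon$ from $M_R$.*

Otherwise there are such contractions $t_n$ with $\operatorname{dist}(t_n,M_n)>\varepsilon$. Take $q$ from Step 1. Let $\sigma_j$ be isometries of $H$ with orthogonal ranges, acting fibrewise, and put $w_j=\sigma_jq\in D_T$. The set $\{w_j^*sw_j:s\in M_j,\ \|s\|\le1+\varepsilon\}$ is small, so it lies within $\varepsilon/2$ of some $M_{n_j}$.

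Choose cofinite sets $T_j\subset T$ decreasing to $\emptyset$, and put
$$t=\sum_j\sigma_j1_{T_j}t_{n_j}1_{T_j}\sigma_j^* .$$
This is a locally compact contraction of propagation at most $r$, and $w_j^*tw_j=t_{n_j}$ in $M$. For some $j$, the element $t$ is within $\varepsilon/2$ of an element of $M_j$. Then $\operatorname{dist}(t_{n_j},M_{n_j})\le\varepsilon$, a contradiction.

**Step 3: control.** *Let $Z_\delta=\{(x,y):\|e_xf_y\|>\delta\}$. For $\delta>0$ and $r\ge0$, there is $R$ such that $(x,y),(x',y')\in Z_\delta$ and $(y,y')\in\Delta_r$ imply $(x,x')\in\Delta_R$.*

Take $R$ from Step 2 with $\varepsilon=\delta^2/2$. Let $U\in x$ and $U'\in x'$. Let $g$ be the partial isometry of a partial translation that takes $y'$ to $y$ and moves points by at most $r$. Using an approximate unit, choose a contraction $m\in M$ such that $\alpha=m1_U$ and $\beta=g1_{U'}m$ satisfy $\|\alpha f_y\|>\delta$ and $\|f_y\beta\|>\delta$.

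The projection $f_y$ commutes with $D_T$. Since $y$ contains arbitrarily separated sets, $f_yMf_y=f_yD_T$. So there are positive $a,b\in D_T$ with
$$f_y\alpha^*\alpha f_y=f_ya,\qquad f_y\beta\beta^*f_y=f_yb.$$
Let $P,Q\in D_T$ be the spectral projections of $a,b$ for $(\delta^2,\infty)$. Then $f_yP\ne0$ and $f_yQ\ne0$.

Choose a partial isometry $w\in D_T$ with $ww^*\le P$ and $w^*w\le Q$, such that at each point of $T$ at least one of these is an equality. The same equality holds throughout some member of $y$, so $f_yw\ne0$. Hence
$$\|\alpha f_yw\beta\|=\|f_ya^{1/2}wb^{1/2}\|\ge\delta^2\|f_yPwQ\|=\delta^2 .$$
Since $1_V\to f_y$ strongly, some $V\in y$ satisfies $\|1_U(1_Vwg)1_{U'}\|>\delta^2/2$. By Step 2, $U$ and $U'$ contain points at distance at most $R$. As $U$ and $U'$ were arbitrary, $(x,x')\in\Delta_R$.

**Step 4: concentration.** *There are $R_0$ and $\delta_0>0$ with the following property. Let $p\in D_S$ and $q\in D_T$ be projections with $qp=p$ in $M$, and suppose $e_xp\ne0$. Then there are $x',y$ with $(x,x')\in\Delta_{R_0}$ and $\|e_{x'}qf_y\|\ge\delta_0$.*

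Take $R_0$ from Step 2 with $r=0$ and $\varepsilon=1/2$. Let $N$ bound the size of the fibres of $\Delta_{R_0}$, and put $\delta_0=1/(2N)$. Let $e$ be the sum of the $e_{x'}$ with $(x,x')\in\Delta_{R_0}$. Then $(1-e)M_{R_0}e_x=0$.

In the universal representation, choose a unit vector $\xi$ in the range of the projection $e_xp$. For each finite partition $T=\bigsqcup V_i$ and each choice of signs, we have $\|(1-e)\sum\pm q1_{V_i}\xi\|\le1/2$. Averaging the squares gives
$$\sum_i\|(1-e)q1_{V_i}\xi\|^2\le\tfrac14,\qquad\text{while}\qquad\sum_i\|q1_{V_i}\xi\|^2=1.$$
Thus $\|eq1_{V_i}\|\ge1/2$ for some $i$. By compactness, there is an ultrafilter $y$ with $\|eq1_V\|\ge1/2$ for all $V\in y$. These norms are monotone in $V$, so one of the at most $N$ points $x'$ satisfies $\|e_{x'}q1_V\|\ge\delta_0$ for all $V\in y$. Now apply (7.1).

**Proof of (1).** Choose $R_0,\delta_0$ that work in both directions, and put $Z=Z_{\delta_0/2}$. The sets $X=\{x:e_x\ne0\}$ and $Y=\{y:f_y\ne0\}$ are unions of $\sim$-classes, and $Z\subset X\times Y$.

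The set $X$ is nonempty. Indeed, by Step 1 some projection $p\in D_S$ is nonzero in $M$, and a character of $\ell^\infty(S)p\subset M$ extends to a state that takes the value $1$ on some $e_xp$. Conversely, Step 1 shows that every $x\in X$ has $e_xp\ne0$ for some such $p$.

Since $q$ commutes with $f_y$, we have $\|e_{x'}f_y\|\ge\|e_{x'}qf_y\|$. So Steps 1 and 4 show that the projections of $Z$ are $\Delta_{R_0}$-dense in $X$ and $Y$.

Now let $S=\Gamma$ and $T=\Lambda$, and fix $(x,y)\in Z$. By freeness, the orbits $\Gamma x$ and $\Lambda y$, with the relations $\Delta_r$, are isometric copies of $\Gamma$ and $\Lambda$. By Step 3, $Z$ relates points of either orbit only to points of the other, and it is controlled in both directions. Its projections are coarsely dense. So it defines a coarse equivalence between $\Gamma$ and $\Lambda$.

**Proof of (2).** Here $I$ and $J$ are the compacts, so $X=\partial S$ and $Y=\partial T$. A constant rank-one projection $p\in D_S$ has $e_xp\ne0$ for all $x\in\partial S$. So a single $q$ serves all $x$ in Step 4, and likewise in the other direction. By upper semicontinuity, there is a closed set $C\subset Z$ whose projections are $\Delta_{R_0}$-dense in $\partial S$ and $\partial T$.

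Put $C_r=\Delta_r\circ C\circ\Delta_r$. Each $C_r$ is closed and satisfies the conclusion of Step 3 in both directions. The set $C'=C_{R_0}$ projects onto $\partial S$ and onto $\partial T$. Choose $r$ such that any two points in a fibre of $C'$, in either direction, are $\Delta_r$-related. Put $C''=C_{R_0+r}$.

Fix $(x,y)\in C'$. Using sufficiently separated members of $x$ and $y$, choose clopen neighbourhoods $U\ni x$ and $V\ni y$ that no fibre of $C''$ meets twice.

The set of points $\Delta_r$-related to $U$ is open and contains the fibre of $C'$ over $y$. By compactness, it contains the nonempty fibres over all $y'$ near $y$. So every $y'$ near $y$ is $C''$-related to a point of $U$. Symmetrically, every $x'$ near $x$ is $C''$-related to a point of $V$.

Thus $C''\cap(U\times V)$ is the graph of a homeomorphism between compact neighbourhoods of $x$ and $y$, sending $x$ to $y$. It restricts to a homeomorphism between clopen neighbourhoods. Finitely many of these homeomorphisms have domains covering $\partial S$ and ranges covering $\partial T$.

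By the hypothesis on $\mathcal P(\mathbb N)/\mathrm{Fin}$, each of them is induced by a partial bijection from $S$ to $T$. The union $F$ of the graphs of these partial bijections has cofinite projections, and $\overline F\cap(\partial S\times\partial T)\subset C''$. By Step 3 and Lemma 7.1, $S$ and $T$ are coarsely equivalent. ∎
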